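\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\mathrm{ess}}

\begin{document}

\title[Oscillator chains with strong pinning]
{Steady state and critical exponent\\ for oscillator chains\\ with strong pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a chain of $N$ oscillators with harmonic coupling and pinning potential $|q|^{2k}/(2k)$, $k>1$, whose ends are attached to heat baths of arbitrary positive temperatures. Let $n=\lfloor (N-1)/2\rfloor$. We prove that if $k<2n/(2n-1)$, then the chain converges exponentially to a unique steady state and its generator has compact resolvent. Compactness fails from this exponent on, and the spectral gap is lost above it. This establishes, for every length, the threshold suggested by the formal analysis of Hairer and Mattingly. To our knowledge it is also the first existence theorem for this model out of equilibrium with more than three oscillators. The proof rests on a weight obtained by integrating the dissipation in time along the transport flow, similar to one in the work of Morimoto and Xu on the Landau equation, and on a sharp lower bound for that weight.
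\end{abstract}

\maketitle

\section{Introduction}\label{S1}

We study a standard model of heat conduction in a solid, in which $N\ge3$ oscillators with positions $q_j\in\RR$ and momenta $p_j\in\RR$ form a chain whose two ends touch heat baths. The energy of a state $z=(q,p)\in\RR^{2N}$ is
\[
H(z)=\sum_{j=1}^N\Big(\frac{p_j^2}{2}+U(q_j)\Big)+\frac12\sum_{j=1}^{N-1}(q_{j+1}-q_j)^2,
\qquad U(q)=\frac{|q|^{2k}}{2k},
\]
with $k>1$, and the motion is governed by
\begin{equation}\label{chain}
\begin{cases}
dq_j=p_j\,dt,\\
dp_j=\big(-U'(q_j)+(\Delta q)_j\big)dt+\mathbf 1_{j\in B}\big(-\gamma_jp_j\,dt+\sigma_j\,dw_j\big).
\end{cases}
\end{equation}
Here $B=\{1,N\}$ and $(\Delta q)_j=\sum_{i\sim j}(q_i-q_j)$, where $i\sim j$ means $|i-j|=1$. The process $w=(w_1,w_N)$ is a standard Brownian motion, and $\sigma_b=\sqrt{2\gamma_bT_b}$ with frictions $\gamma_b>0$ and temperatures $T_b>0$. The generator is the degenerate kinetic Fokker--Planck operator
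\[
L=X+\sum_{b\in B}\gamma_b\big(T_b\partial_{p_b}^2-p_b\partial_{p_b}\big),
\qquad X=p\cdot\nabla_q-\nabla_qH\cdot\nabla_p .
\]

For $T_1=T_N$ the Gibbs measure is invariant. For $T_1\ne T_N$ there is an explicit formula in the harmonic case \cite{RLL}, but for anharmonic chains even the existence of an invariant probability measure, or steady state, is a difficult question \cite{BLR}. It has been answered when the coupling potential grows at least as fast as the pinning potential, see \cite{EPR,EH,RT,Ca,CEHR}.

The case $k>1$ belongs to the opposite regime. An oscillator of high energy then vibrates too fast to share this energy efficiently with its neighbours, and a localized oscillation, called a breather, appears. The largest distance from a site to the baths is $n=\lfloor (N-1)/2\rfloor$. Hairer and Mattingly \cite{HM} found by a formal computation, supported by simulations, that a breather at this distance loses energy at a rate of order $H^\theta$, where
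\begin{equation}\label{theta}
\theta=1-\frac{2n(k-1)}{k},\qquad\text{so that}\quad \theta>0\iff k<k_*:=\frac{2n}{2n-1}.
\end{equation}
This singles out $k_*$ as the expected threshold for compactness of the resolvent and for the spectral gap. They proved the existence of a steady state for $N=3$ and $k>3/2$. They also proved that $0$ lies in the essential spectrum for $N=3$, $k>2$ and for $N\ge5$, $k>3/2$.

In this article we show that $k_*$ is the true threshold for every $N$. Let $z_t$ be the solution of \eqref{chain} with $z_0=z$, and let $P_tf(z)=\EE f(z_t)$. We put $T_*=\max\{T_1,T_N\}$, fix $0<\beta<1/T_*$, and define
\[
W=e^{\beta H},\qquad \cH=L^2(\RR^{2N},W^{-2}dz).
\]
Then $P_t$ is a strongly continuous semigroup on $\cH$ (Lemma \ref{L2bound}), whose generator is again written $L$. For $T_1=T_N$ and $\beta=1/(2T_*)$, the space $\cH$ is the $L^2$ space of the Gibbs measure. We denote by $\|\cdot\|_{\ess}$ the distance to the compact operators on $\cH$.

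\begin{theorem}\label{main}
Let $N\ge3$ and $k>1$, and let the frictions and temperatures be arbitrary positive numbers.

{\rm (i)} If $k<k_*$, then \eqref{chain} has a unique invariant probability measure $\pi$. It satisfies $\pi(W)<\infty$, and there are $C,c>0$ such that for all $t\ge0$
\begin{align}
\sup_{|f|\le W}|P_tf(z)-\pi(f)|&\le Ce^{-ct}\,W(z),\qquad z\in\RR^{2N},\label{conv1}\\
\|P_tf-\pi(f)\|_{\cH}&\le Ce^{-ct}\|f\|_{\cH},\qquad f\in\cH.\label{conv2}
\end{align}
Moreover, $P_t$ is compact on $\cH$ for $t>0$, the resolvent of $L$ is compact, and there is $c_0>0$ such that
\begin{equation}\label{gain}
e^{c_0\min\{1,t\}H^\theta}P_t\ \text{ is bounded on $\cH$ for every $t>0$}.
\end{equation}

{\rm (ii)} If $k\ge k_*$, then neither $P_t$ nor the resolvent of $L$ is compact.

{\rm (iii)} If $k>k_*$, then $\|P_t\|_{\ess}\ge1$ for all $t>0$, and no probability measure $\pi$ satisfies \eqref{conv1} or \eqref{conv2}.
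\end{theorem}

For $k=k_*$ we also obtain a steady state at low temperatures, which covers the quartic chain of four oscillators (Remark \ref{endpoint}). Apart from this case, we do not decide whether a steady state exists when $k\ge k_*$, $N\ge4$ and $T_1\neq T_N$.

The closest earlier work is \cite{HM}. We know of no previous existence theorem for \eqref{chain} with $N\ge4$ and $T_1\ne T_N$. Part (iii) overlaps with \cite{HM} in the ranges recalled above, and its new content is mainly the interval $k_*<k\le3/2$. Related results concern two oscillators \cite{Ha}, chains of three or four rotors \cite{CEP,CE}, and damped chains without noise \cite{CEW,DLS}. Our method resembles that of Morimoto and Xu \cite{MX}, who integrate the dissipation along the transport flow, use the result as an exponential weight, and bound it from below by an inequality of Ukai. For oscillator chains, the use of the dissipation over a short time interval together with the function $e^{\beta H}$ goes back to Rey-Bellet and Thomas \cite{RT}. Their lower bound comes from a high energy scaling limit, and when $k>1$ the oscillators decouple in that limit. We replace it by an inequality which keeps track of the small coupling. Breathers are constructed as in MacKay and Aubry \cite{MA}.

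Here is the plan. Section \ref{S2} introduces the time integral weight and proves its sharp lower bound. Section \ref{S3} derives from it the estimates of the semigroup with exponential weights. In Section \ref{S4} we decompose the dynamics near a breather and show that it loses energy slowly when $k\ge k_*$. These results are assembled in Section \ref{S5}.

\section{Time integral weight along the Hamiltonian flow}\label{S2}

We first note that \eqref{chain} can be solved for each continuous path $w$ with $w(0)=0$. The substitution $\tilde p_b=p_b-\sigma_bw_b$ turns it into an ordinary differential equation whose right-hand side is $C^1$ in the state and in $w$. Since $|\nabla_qH|\le C(1+H)$, the function $H(q,\tilde p)$ grows at most exponentially on bounded time intervals, in both directions of time. Hence solutions are global, and $(z,w)\mapsto z_t$ is of class $C^1$.

\medskip
\noindent{\bf The model of the Kolmogorov equation.}
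For $\partial_t+v\cdot\nabla_x-\Delta_v$, the Fourier mode $(\eta,\xi)$ is damped with the exponent $\int_0^t|\xi+\rho\eta|^2d\rho$. Ukai's inequality bounds this integral from below by $c(t|\xi|^2+t^3|\eta|^2)$, see \cite[Lemma 2.1]{MX}. In other words, the time integral of the dissipated variable controls the variable which is not dissipated. We need such a statement for a long chain with merely bounded coefficients.

\begin{lemma}\label{ukai}
Let $K,C_0>0$. There is $C=C(N,K,C_0)$ with the following property. If $\omega\ge1$, $I=[0,K/\omega]$, and $x\in C^2(I;\RR^N)$ solves
\[
\ddot x_j+a_j(t)x_j=\sum_{i\sim j}x_i,\qquad |a_j(t)|\le C_0\omega^2,\qquad 1\le j\le N,
\]
then
\begin{equation}\label{obs}
\int_I|x|^2dt\le C\omega^{4n}\int_I(x_1^2+x_N^2)\,dt.
\end{equation}
\end{lemma}

\begin{remark}
The rescaling in the proof is the usual one for chains of Kolmogorov type, see \cite{DM}. The power $\omega^{4n}$ is attained by the velocity of the breather in Lemma \ref{breather}.
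\end{remark}

\begin{proof}
Put $d_j=\min\{j-1,N-j\}\le n$ and $u_j(s)=\omega^{-2d_j}x_j(s/\omega)$ for $s\in[0,K]$. Then
\begin{equation}\label{resc}
u_j''+\tilde a_ju_j=\sum_{i\sim j}\omega^{2(d_i-d_j-1)}u_i,\qquad |\tilde a_j|\le C_0,
\end{equation}
and all the coefficients on the right are at most $1$. Let $\|\cdot\|$ be the norm of $L^2(0,K)$ and $M=\max_j\|u_j\|$. By \eqref{resc} we have $\|u_j\|_{H^2}\le CM$ for all $j$.

Suppose that $d_j=j-1\ge1$. In the equation for $u_{j-1}$ the coefficient of $u_j$ equals $1$, so that
\[
u_j=u_{j-1}''+\tilde a_{j-1}u_{j-1}-\omega^{-4}u_{j-2},
\]
with the convention $u_0=0$. Thus $\|u_j\|_{H^{-2}}\le C(\|u_{j-1}\|+\|u_{j-2}\|)$. Since $H^2(0,K)$ is compactly embedded in $L^2(0,K)$, Ehrling's inequality gives, for every $\eps>0$,
\[
\|u_j\|\le\eps M+C_\eps\big(\|u_{j-1}\|+\|u_{j-2}\|\big).
\]
The symmetric inequality holds when $d_j=N-j\ge1$. By induction on $d_j$, for every $\eps>0$ there is $C_\eps'$ such that
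\[
\|u_j\|\le\eps M+C'_\eps\big(\|u_1\|+\|u_N\|\big),\qquad 1\le j\le N.
\]
The choice $\eps=1/2$ yields $M\le C(\|u_1\|+\|u_N\|)$, which implies \eqref{obs}.
\end{proof}

Let $\Phi_t$ be the flow of the transport operator $X$. We set
\[
D(z)=p_1^2+p_N^2,\qquad \Psi(t,z)=\int_0^tD(\Phi_\rho z)\,d\rho,
\]
so that $(\partial_t-X)\Psi=D$. To an energy $E\ge1$ we associate the frequency and the time
\[
\omega=E^{\frac{k-1}{2k}},\qquad \tau=K/\omega,
\]
where $K=K(N,k)$ is fixed in the next proof. On the set $\{H\le2E\}$ we have
\begin{equation}\label{sizes}
|q|\le CE^{\frac1{2k}},\qquad |q\cdot p|\le CE/\omega,\qquad 0\le U''(q_j)\le C\omega^2 .
\end{equation}

\begin{proposition}\label{lower}
There is $c=c(N,k)>0$ such that
\[
\Psi(\tau,z)\ge c\,\tau E^\theta\qquad\text{whenever}\quad E/2\le H(z)\le2E.
\]
\end{proposition}

\begin{proof}
Since $k>1$, we have $q\cdot\nabla_qH\ge2H-|p|^2$. Along the flow $\Phi_t$ it follows that
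\[
\frac d{dt}(q\cdot p)=|p|^2-q\cdot\nabla_qH\le2|p|^2-2H.
\]
By \eqref{sizes}, if $K$ is large enough, then
\[
\int_0^\tau|p|^2dt\ge\frac{\tau E}2-\frac{CE}\omega\ge\frac{\tau E}4.
\]
Differentiating the equations of motion gives $\ddot p_j+U''(q_j)p_j=(\Delta p)_j$. Hence Lemma \ref{ukai} applies to $x=p$, and $\tau E\le C\omega^{4n}\Psi(\tau,z)$. Finally $E\omega^{-4n}=E^\theta$.
\end{proof}

We next show that over the time $\tau$ the weight is stable under the action of the baths.

\begin{proposition}\label{stable}
There are $c_1,C_1>0$, with $c_1$ independent of the temperatures, such that the following holds for every continuous path $w$. If $\tau\le1$ and $E/2\le H(z_s)\le2E$ for $0\le s\le\tau$, then
\[
\int_0^\tau D(z_s)\,ds\ge2c_1\tau E^\theta-C_1\tau\sup_{0\le s\le\tau}|w(s)|^2 .
\]
\end{proposition}

\begin{proof}
Write $\Phi_sz=(\bar q(s),\bar p(s))$ and $\delta=\omega|q-\bar q|+|p-\bar p|$. By \eqref{sizes} we have $|\nabla_qH(q)-\nabla_qH(\bar q)|\le C\omega^2|q-\bar q|$, and therefore
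\[
\delta(s)\le C\omega\int_0^s\delta\,d\rho+C\int_0^\tau D(z_\rho)^{1/2}d\rho+C'\sup_{[0,\tau]}|w| .
\]
Only $C'$ depends on the temperatures. Since $\omega\tau=K$, Gronwall's lemma gives $\delta^2\le C\tau\int_0^\tau D(z_\rho)d\rho+C'\sup|w|^2$. Consequently
\[
\Psi(\tau,z)\le2\int_0^\tau D(z_s)ds+2\tau\sup_{[0,\tau]}\delta^2
\le C\int_0^\tau D(z_s)ds+C'\tau\sup_{[0,\tau]}|w|^2,
\]
and Proposition \ref{lower} concludes the proof.
\end{proof}

\section{Semigroup estimates with exponential weights}\label{S3}

Put $\Lambda=\gamma_1T_1+\gamma_NT_N$. It\^o's formula gives the energy balance
\begin{equation}\label{balance}
dH(z_t)=\Lambda\,dt+\sum_{b\in B}\big(-\gamma_bp_b^2\,dt+\sigma_bp_b\,dw_b\big).
\end{equation}
For $0<\alpha<1/T_*$ let $\kappa_\alpha=\min_b\alpha\gamma_b(1-\alpha T_b)>0$. Then $Le^{\alpha H}\le(\alpha\Lambda-\kappa_\alpha D)e^{\alpha H}$. Hence $e^{\alpha H(z_t)-\alpha\Lambda t}$ and
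\[
Z^\alpha_t=\exp\Big(\alpha H(z_t)-\alpha\Lambda t+\kappa_\alpha\int_0^tD(z_s)\,ds\Big)
\]
are nonnegative supermartingales. In particular
\begin{equation}\label{crude}
P_te^{\alpha H}\le e^{\alpha\Lambda t}e^{\alpha H}.
\end{equation}

\begin{proposition}\label{moment}
Let $k<k_*$. There is $c>0$, and for each $0<t\le1$ there is $C_t>0$, such that
\begin{equation}\label{lyap}
P_tW\le C_t\,e^{-ctH^\theta}W .
\end{equation}
\end{proposition}

\begin{proof}
In view of \eqref{crude} we may assume that $E=H(z)$ is as large as we wish in terms of $t$. In particular $\tau\le t$. Fix $\beta<\alpha<1/T_*$ and put $r=\alpha/\beta$, $r'=r/(r-1)$. Let $S$ be the first time at which $H(z_s)$ leaves the interval $(E/2,2E)$.

The probability that $S\le t$ and $H(z_S)=2E$ is at most $Ce^{-\alpha E}$, by optional stopping for $e^{\alpha H(z_s)-\alpha\Lambda s}$. Optional stopping for $e^{-\beta\Lambda s}W(z_s)$ then gives
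\begin{equation}\label{exit}
\EE\big[W(z_t)\mathbf 1_{S\le t}\big]\le C\,\EE\big[W(z_S)\mathbf 1_{S\le t}\big]
\le C\big(e^{-\beta E/2}+e^{-(\alpha-\beta)E}\big)W(z).
\end{equation}

On the event $\{S>t\}$ we apply Proposition \ref{stable} on each interval $[i\tau,(i+1)\tau]$ contained in $[0,t]$. There are $l=\lfloor t/\tau\rfloor\ge t/(2\tau)$ such intervals, and so
\[
\int_0^tD(z_s)ds\ge c_1tE^\theta-C_1\Xi,\qquad
\Xi=\tau\sum_{i=0}^{l-1}\sup_{0\le s\le\tau}|w(i\tau+s)-w(i\tau)|^2 .
\]
The terms of $\Xi$ are independent copies of $\tau^2\xi^2$, where $\xi=\sup_{[0,1]}|w|$ has Gaussian tails. Thus, for each fixed $a>0$ and for small $\tau$,
\begin{equation}\label{xi}
\EE e^{a\Xi}\le(1+C_a\tau^2)^{1/\tau}\longrightarrow1\qquad(E\to\infty).
\end{equation}
On $\{S>t\}$ we have
\[
W(z_t)\le e^{\beta\Lambda t}(Z_t^\alpha)^{1/r}\exp\Big(-\frac{\kappa_\alpha}r\big(c_1tE^\theta-C_1\Xi\big)\Big).
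\]
Since $\EE Z_t^\alpha\le W(z)^r$, H\"older's inequality yields
\begin{equation}\label{stay}
\EE\big[W(z_t)\mathbf 1_{S>t}\big]\le
e^{\beta\Lambda t-\kappa_\alpha c_1tE^\theta/r}\big(\EE e^{r'\kappa_\alpha C_1\Xi/r}\big)^{1/r'}W(z).
\end{equation}
As $\theta<1$, the estimate \eqref{lyap} follows from \eqref{exit}, \eqref{xi} and \eqref{stay}.
\end{proof}

To pass to $\cH$ we put $\tilde P_tg=W^{-1}P_t(Wg)$. The action of $P_t$ on $\cH$ is unitarily equivalent to that of $\tilde P_t$ on $L^2(dz)$.

\begin{lemma}\label{L2bound}
For every $k>1$ we have
\begin{equation}\label{endpoints}
\|\tilde P_t\|_{L^\infty\to L^\infty}\le e^{\beta\Lambda t},\qquad
\|\tilde P_t\|_{L^1\to L^1}\le e^{(\gamma_1+\gamma_N)t},
\end{equation}
and $P_t$ is a strongly continuous semigroup on $\cH$. If $k<k_*$, then \eqref{gain} holds.
\end{lemma}

\begin{proof}
The first bound is \eqref{crude}. For fixed $w$, the map $z\mapsto z_t$ is a $C^1$ diffeomorphism with Jacobian $e^{-(\gamma_1+\gamma_N)t}$. Its inverse $z\mapsto\hat z_t$ is obtained by solving the equation with the opposite drift, driven by the Brownian motion $s\mapsto w(t-s)-w(t)$. The corresponding generator is $\hat L=-X+\sum_b\gamma_b(T_b\partial_{p_b}^2+p_b\partial_{p_b})$, and
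\[
\hat LW^{-1}=-\beta\sum_{b\in B}\gamma_b\big(T_b+(1-\beta T_b)p_b^2\big)W^{-1}\le0 .
\]
Hence $\EE W^{-1}(\hat z_t)\le W^{-1}(z)$. For $g\ge0$ a change of variables now gives
\[
\int\tilde P_tg\,dz=e^{(\gamma_1+\gamma_N)t}\int W(z)g(z)\,\EE W^{-1}(\hat z_t)\,dz\le e^{(\gamma_1+\gamma_N)t}\int g\,dz .
\]
This proves \eqref{endpoints}.

By the Cauchy--Schwarz inequality, $|\tilde P_tg|^2\le(\tilde P_t1)\,\tilde P_t|g|^2$. Together with \eqref{endpoints} this gives $\|P_t\|_{\cH\to\cH}\le e^{Ct}$. Strong continuity holds on bounded continuous functions by dominated convergence, and these are dense in $\cH$. If $k<k_*$ and $0<t\le1$, then $\tilde P_t1\le C_te^{-ctH^\theta}$ by \eqref{lyap}, and the same inequality gives \eqref{gain} with $c_0=c/2$. For $t>1$ we write $P_t=P_1P_{t-1}$.
\end{proof}

\section{Decomposition of the dynamics near a breather}\label{S4}

Let $j_0=n+1$ and $r_j=|j-j_0|$, so that $r_b\ge n$ for $b\in B$. In this section $A$ is a large amplitude, and
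\[
\omega=A^{k-1},\qquad A_j=A\omega^{-2r_j},\qquad \omega_j=A_j^{k-1},\qquad \eps_A=A\omega^{1-2n}.
\]
Note that $\eps_A=1$ if $k=k_*$, while $\eps_A$ is a negative power of $A$ if $k>k_*$.

Let $\phi$ solve $\phi''+U'(\phi)=0$ with $\phi(0)=1$ and $\phi'(0)=0$, and let $2\ell$ be its minimal period. Denote by $\cX^i$ the space of even $C^i$ functions $x$ on $\RR$ with $x(s+\ell)=-x(s)$. Then $\phi\in\cX^2$, and $\partial_s^2:\cX^2\to\cX^0$ is an isomorphism. We define nonzero functions $\phi_r\in\cX^2$ by $\phi_0=\phi$ and $\phi_r''=\phi_{r-1}$.

\begin{lemma}\label{breather}
For large $A$, the system $\ddot Q_j=-U'(Q_j)+(\Delta Q)_j$ has a periodic solution
\[
Q_j(t)=A_jx_j(\omega t),
\]
where $x_j\in\cX^2$ depends on $A$ and tends to $\phi_{r_j}$ in $\cX^2$ as $A\to\infty$.
\end{lemma}

\begin{proof}
If $\nu_j$ is the number of neighbours of $j$, the system reads
\[
x_j''+\omega^{-4(k-1)r_j}U'(x_j)+\nu_j\omega^{-2}x_j-\sum_{i\sim j}\omega^{2(r_j-r_i-1)}x_i=0 .
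\]
The left-hand side defines a $C^1$ map from $(\cX^2)^N$ to $(\cX^0)^N$. This map and its derivative depend continuously on the parameter $1/\omega\ge0$. At $1/\omega=0$ the system becomes
\[
x_{j_0}''+U'(x_{j_0})=0,\qquad x_j''=x_{j'}\quad(j\ne j_0),
\]
where $j'$ is the neighbour of $j$ on the side of $j_0$. It is solved by $x_j=\phi_{r_j}$.

The linearization at this solution is triangular, with diagonal entries $\partial_s^2$ and $\partial_s^2+U''(\phi)$. The latter is a compact perturbation of an isomorphism. Since $\lambda\phi(\lambda^{k-1}s)$ solves the same equation as $\phi$ for all $\lambda>0$, the even solutions of $\xi''+U''(\phi)\xi=0$ are the multiples of $\phi+(k-1)s\phi'$. This function is not periodic. Hence the linearization is invertible, and the implicit function theorem applies.
\end{proof}

Put $z^A=(Q(0),\dot Q(0))$ and $E_A=H(z^A)$, which is of order $A^{2k}$. The main result of this section is the following.

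\begin{proposition}\label{slow}
Let $k\ge k_*$ and $m=(\log A)^2$. There is $C_2>0$ such that, for large $A$ and $|z-z^A|\le A^{-2k}$,
\[
\PP\Big(\inf_{0\le t\le m}H(z_t)\ge E_A-C_2(1+\eps_Am)\Big)\ge\frac12 .
\]
\end{proposition}

\begin{proof}
Write $y=q-Q$ and $v=\dot y=p-\dot Q$. We divide the sites other than $j_0$ into inner and outer sites,
\[
\cI=\{j\ne j_0:\ 2r_j(k-1)<1\},\qquad \cO=\{j:\ 2r_j(k-1)\ge1\}.
\]
For $j\in\cI$ both $\omega_j$ and $\omega/\omega_j$ are positive powers of $A$, and $\cI$ is empty unless $k<3/2$. For $j\in\cO$ we have $|Q_j|\le C$. Since $k\ge k_*$, we have $B\subset\cO$ and
\begin{equation}\label{bathsize}
|\dot Q_b|\le C\eps_A\le C,\qquad |Q_b|\le C/\omega\qquad(b\in B).
\end{equation}

For $j\notin\cO$ put $Y_j=(\omega_jy_j,v_j)$. For $j\in\cO$ let $\bar U_j(y)\ge0$ be the average over one period of
\[
U(Q_j(t)+y)-U(Q_j(t))-U'(Q_j(t))y .
\]
With $\tilde y_j=y_j\mathbf 1_{j\in\cO}$, we define the energy of the outer sites by
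\[
\cE=\sum_{j\in\cO}\Big(\frac{v_j^2}2+\bar U_j(y_j)\Big)+\frac12\sum_{j=1}^{N-1}(\tilde y_{j+1}-\tilde y_j)^2 .
\]
Initially $\cE$ and all the $Y_j$ are $o(1)$ as $A\to\infty$. Let $S$ be the minimum of $m$ and the first time at which one of the inequalities
\begin{equation}\label{boot}
\cE<m^2,\qquad |Y_j|<m^3\quad(j\in\cI),\qquad |Y_{j_0}|<m^6
\end{equation}
fails. Since $\tilde y_{j_0}=0$, on $[0,S]$ we have
\begin{equation}\label{apriori}
|y_j|+|v_j|\le Cm\quad(j\in\cO),\qquad |y_j|\le m^6/\omega_j\le1\quad(j\notin\cO).
\end{equation}
The estimates in the first three steps hold on $[0,S]$, uniformly with respect to the noise.

\smallskip
\emph{Step 1: the inner sites.} Let $j\in\cI$. As $k<3/2$, the function $U''$ is globally H\"older continuous. Hence by \eqref{apriori} we have $\ddot y_j+U''(Q_j)y_j=f_j$ with $|f_j|\le Cm$, that is,
\[
\dot Y_j=\omega_j\begin{pmatrix}0&1\\-a(t)&0\end{pmatrix}Y_j+\begin{pmatrix}0\\f_j\end{pmatrix},
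\qquad a(t)=U''(x_j(\omega t)).
\]
The coefficient $a$ is bounded and periodic. By Lemma \ref{breather} its mean $\bar a$ is bounded below by a positive constant. Put $\eta=2\ell\omega_j/\omega$, which tends to $0$. The propagator $M$ of the homogeneous system over one period satisfies
\[
M=\mathrm{Id}+\eta\begin{pmatrix}0&1\\-\bar a&0\end{pmatrix}+O(\eta^2),\qquad\det M=1 .
\]
It therefore preserves the quadratic form
\[
-\eta^{-1}\det(\zeta,M\zeta)=\bar a\zeta_1^2+\zeta_2^2+O(\eta|\zeta|^2),
\]
which is uniformly equivalent to $|\zeta|^2$. So all the powers of $M$ are uniformly bounded, and so is the propagator between any two times. Duhamel's formula gives $|Y_j|\le Cm^2$.

\smallskip
\emph{Step 2: the central site.} In this step we omit the index $j_0$. Put
\[
V(q)=U(q)+q^2,\qquad g=Q_{j_0-1}+Q_{j_0+1},\qquad f=y_{j_0-1}+y_{j_0+1}.
\]
Then $\ddot Q+V'(Q)=g$ and $\ddot q+V'(q)=g+f$, with
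\[
|g|\le CA\omega^{-2},\qquad|\dot g|\le CA\omega^{-1},\qquad |f|\le Cm,\qquad|\dot f|\le Cm^3 .
\]
The difference of energies $e=\frac12\dot q^2+V(q)-\frac12\dot Q^2-V(Q)$ satisfies $e(0)=O(1)$ and $\dot e=\dot qf+vg$. Integrating $\dot qf$ by parts and using $|q|\le CA$, we get $|e|\le CAm^4$. Since $|V''|\le C\omega^2$ between $q$ and $Q$, Taylor's formula gives
\[
e=\dot Qv+V'(Q)y+O(|Y|^2)=\dot Qv-\ddot Qy+gy+O(|Y|^2).
\]
The last two terms are $O(A)$. Consider the vector
\[
Z=\frac{(\omega\dot Q,\ddot Q)}{A\omega^2}=(x',x'')(\omega t).
\]
Its length is bounded above and below, because $(\phi',\phi'')$ never vanishes. We have shown that
\[
|\det(Z,Y)|=\frac{|\dot Qv-\ddot Qy|}{A\omega}\le\frac{Cm^4}\omega .
\]
Thus $Y=\lambda Z+Y^\perp$ with $Z\cdot Y^\perp=0$ and $|Y^\perp|\le Cm^4/\omega$.

It remains to bound $\lambda$. Let $R=V'(Q+y)-V'(Q)-V''(Q)y$. If $k\le3/2$, then $|R|\le C|y|^{2k-1}$. If $k>3/2$, then $|R|\le CA^{2k-3}y^2\le Cm^{12}/A$. In both cases $|R|\le C$. With the bounded matrix
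\[
J=\begin{pmatrix}0&1\\-\omega^{-2}V''(Q)&0\end{pmatrix}
\]
we have $\dot Y=\omega JY+(0,f-R)$ and $\dot Z=\omega JZ+O(\omega^{-3})$. Differentiating $Z\cdot Y^\perp=0$, we find
\[
\dot\lambda|Z|^2=\dot Z\cdot Y^\perp+Z\cdot(\dot Y-\lambda\dot Z)
=O\big(\omega|Y^\perp|+|f|+|R|+|\lambda|\omega^{-3}\big)=O(m^4).
\]
Hence $|Y_{j_0}|\le Cm^5$.

\smallskip
\emph{Step 3: the outer sites.} For $j\in\cO$ the function
\[
G_j(t,y)=U'(Q_j(t)+y)-U'(Q_j(t))-\bar U_j'(y)
\]
has mean zero in $t$. It\^o's formula gives
\begin{align*}
d\cE={}&\Lambda\,dt+\sum_{b\in B}\big(-\gamma_bv_b(v_b+\dot Q_b)\,dt+\sigma_bv_b\,dw_b\big)\\
&+\sum_{j\in\cO}v_j\Big(-G_j(t,y_j)+\sum_{i\sim j,\ i\notin\cO}y_i\Big)dt .
\end{align*}
We claim that the time integral of the second line is $o(1)$. For the terms $v_jy_i$ this follows from \eqref{apriori}. For $j\in B$ it follows from \eqref{bathsize}, which gives $|G_j|\le Cm^{2k}/\omega$. For $j\in\cO\setminus B$ put $F_j(t,y)=\int_0^tG_j(s,y)ds$. As the period is $2\ell/\omega$, we have $|F_j|+|\partial_yF_j|\le Cm^{2k}/\omega$ for $|y|\le Cm$. Moreover $v_j$ is of class $C^1$ with $|\dot v_j|\le Cm^{2k}$. The claim then follows from
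\[
v_jG_j=\frac d{dt}\big(v_jF_j(t,y_j)\big)-\dot v_jF_j-v_j^2\,\partial_yF_j .
\]
With $M_t=\sum_b\sigma_b\int_0^tv_b\,dw_b$, we obtain for $t\le S$
\begin{equation}\label{outer}
\cE(t)=\Lambda t-\sum_{b\in B}\gamma_b\int_0^tv_b(v_b+\dot Q_b)\,ds+M_t+o(1).
\end{equation}

\smallskip
\emph{Step 4: conclusion.} We apply the exponential martingale inequality to $M$, whose quadratic variation is $2\sum_b\gamma_bT_b\int_0^t v_b^2ds$, and Doob's inequality to $\sum_b\sigma_b\int_0^t\dot Q_bdw_b$. For a suitable $C$, with probability at least $1/2$ we have for all $t\le m$
\[
M_t\le C+\frac14\sum_{b\in B}\gamma_b\int_0^tv_b^2\,ds,\qquad
\Big|\sum_{b\in B}\sigma_b\int_0^t\dot Q_b\,dw_b\Big|\le C\eps_A\sqrt m .
\]
On this event, \eqref{outer} and \eqref{bathsize} give
\begin{equation}\label{outerbound}
\cE(t)+\frac12\sum_{b\in B}\gamma_b\int_0^tv_b^2\,ds\le Cm\qquad(t\le S).
\end{equation}
Together with Steps 1 and 2, this shows that for large $A$ all the inequalities \eqref{boot} are strict at time $S$. Hence $S=m$.

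We now subtract \eqref{outer} from the integrated form of \eqref{balance}, using $p_b=v_b+\dot Q_b$. This gives
\[
H(z_t)-H(z)=\cE(t)-\sum_{b\in B}\gamma_b\int_0^t\dot Q_b(v_b+\dot Q_b)\,ds+\sum_{b\in B}\sigma_b\int_0^t\dot Q_b\,dw_b+o(1).
\]
Here $\cE\ge0$. Both sums are $O(\eps_Am)$, by \eqref{bathsize}, \eqref{outerbound} and the choice of the event. Since $|H(z)-E_A|\le C/A$, the proposition is proved.
\end{proof}

\section{End of the proof of Theorem \ref{main}}\label{S5}

We begin with the continuity of the transition probabilities. The next two subsections prove part (i), and the last one proves parts (ii) and (iii).

\subsection{Continuity of the transition probabilities}

Since $U$ need not be smooth, H\"ormander's theorem is not available. We use instead a known argument on images of Gaussian measures, compare \cite{ABP}. Let $d_{TV}\in[0,1]$ be the total variation distance.

\begin{lemma}\label{tv}
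For $t>0$, the map $z\mapsto P_t(z,\cdot)$ is continuous for $d_{TV}$.
\end{lemma}

\begin{proof}
Let $F(z,w)=z_t$. We first show that $D_wF(z,w)$ maps the Cameron--Martin space onto $\RR^{2N}$, for every $(z,w)$. Take a covector which annihilates the range, and let $(\xi,\zeta)$ solve the adjoint linearized system
\[
\dot\xi_j=U''(q_j)\zeta_j-(\Delta\zeta)_j,\qquad \dot\zeta_j=-\xi_j+\mathbf 1_{j\in B}\gamma_j\zeta_j
\]
with this covector as value at time $t$. Then $\sum_b\sigma_b\int_0^t\zeta_b\dot h_b\,ds=0$ for all Cameron--Martin paths $h$, so $\zeta_1\equiv0$. The equations give successively $\xi_1\equiv0$, $\zeta_2\equiv0$, $\xi_2\equiv0$, and so on. Hence the covector vanishes.

Fix $z^0$ and an orthonormal basis $(e_i)$ of the Cameron--Martin space consisting of smooth paths. For a set $I$ of $2N$ indices, let $O_I$ be the open set of paths $w$ for which $D_wF(z^0,w)$ is invertible on the span of $(e_i)_{i\in I}$. These countably many sets cover the Wiener space. It thus suffices to restrict the Wiener measure to a Borel subset of one $O_I$, and to show that its image under $F(z,\cdot)$ converges in total variation as $z\to z^0$.

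Write $w=w^\perp+\sum_{i\in I}s_ie_i$, where $s$ is a standard Gaussian vector independent of $w^\perp$. By Fubini's theorem and dominated convergence we may fix $w^\perp$. We then have maps $F_z:\RR^{2N}\to\RR^{2N}$ with $F_z\to F_{z^0}$ in $C^1_{loc}$, and an integrable density which vanishes outside the open set where $DF_{z^0}$ is invertible. This density is an $L^1$ limit of finite sums of continuous functions, each supported in a ball on which $DF_{z^0}$ is close to a fixed invertible matrix. On such a ball $F_z$ is a diffeomorphism for $z$ near $z^0$, and the change of variables formula shows that the image densities converge in $L^1$. Since taking images does not increase the total variation, the lemma follows.
\end{proof}

\subsection{Existence and uniqueness of the steady state}\label{S52}

Let $k<k_*$. By Proposition \ref{moment}, we have $P_1W\le\varrho W+C$ for some $\varrho<1$. Hence
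\begin{equation}\label{drift}
P_lW\le\varrho^lW+C_3\qquad\text{for all integers } l\ge0 .
\end{equation}

Consider \eqref{chain} with $w=0$. Then $\dot H=-\sum_b\gamma_bp_b^2$, so $p_1\equiv p_N\equiv0$ on every orbit contained in a limit set. Such an orbit is Hamiltonian. Lemma \ref{ukai}, applied to $x=p$, gives $p\equiv0$ on it. Then $\nabla_qH=0$, and so $q=0$. Thus $H(z_t)$ decreases to $0$, and the convergence is uniform on compact sets by Dini's theorem.

By Lemma \ref{tv} there is an open ball $\mathcal B$ about the origin on which the laws $P_1(z,\cdot)$ are at mutual distance at most $1/2$. Put $R=8C_3$. Choose an integer $l$ so large that $\varrho^l\le1/2$ and that the flow with $w=0$ sends $\{W\le R\}$ into $\mathcal B$ at time $l-1$. The solution is continuous in $(z,w)$ and the Wiener measure has full support. Hence $P_{l-1}(\cdot,\mathcal B)$ is lower semicontinuous and positive on the compact set $\{W\le R\}$. It follows that, for some $0<a<1$,
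\[
d_{TV}\big(P_l(z,\cdot),P_l(z',\cdot)\big)\le1-a\qquad\text{if } W(z),W(z')\le R .
\]

We conclude with the proof of Harris' theorem given in \cite{HM2}. Put $\eps=a/(2C_3)$ and $\Sigma=W(z)+W(z')$. A function with $|f|\le1+\eps W$ is the sum of two functions bounded by $1$ and by $\eps W$. Hence \eqref{drift} gives
\[
|P_lf(z)-P_lf(z')|\le
\begin{cases}
2-a+\frac12\eps\Sigma&\text{if }\Sigma\le R,\\
2+\frac34\eps\Sigma&\text{if }\Sigma>R.
\end{cases}
\]
In both cases the bound is at most $\varrho'(2+\eps\Sigma)$, with a fixed $\varrho'<1$. By \cite[Lemma 2.1]{HM2},
\[
\sup_{z,z'}\frac{|f(z)-f(z')|}{2+\eps\Sigma}=\inf_{\lambda\in\RR}\sup_z\frac{|f(z)-\lambda|}{1+\eps W(z)} .
\]
Therefore $P_l$ is a strict contraction on the probability measures with $\mu(W)<\infty$, for the complete distance $\int(1+\eps W)\,d|\mu-\mu'|$. Its fixed point $\pi$ is invariant under every $P_t$, because $P_t$ commutes with $P_l$ and preserves this class of measures. The contraction and \eqref{crude} give \eqref{conv1}. Applying \eqref{conv1} to bounded functions shows that there is no other invariant probability measure.

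\begin{remark}\label{endpoint}
Let $k=k_*$ and $\beta\le1/(4T_*)$, and take $t=1$, $\alpha=2\beta$ in the proof of Proposition \ref{moment}. Then $\theta=0$ and $\kappa_\alpha\ge\beta\min_b\gamma_b$, so \eqref{exit}--\eqref{stay} give
\[
\limsup_{H(z)\to\infty}\frac{P_1W(z)}{W(z)}\le\exp\Big(\beta\Lambda-\frac{\beta c_1}2\min_b\gamma_b\Big).
\]
Recall that $c_1$ does not depend on the temperatures. If they are so low that $2\Lambda<c_1\min_b\gamma_b$, then \eqref{drift} holds. The argument above then gives a unique steady state, which satisfies \eqref{conv1}.
\end{remark}

\subsection{Compactness and spectral gap}

Let $k<k_*$ and $0<t\le1$. By Lemma \ref{tv}, and by \eqref{crude} with some $\alpha>\beta$ to control the tails of $W$, the family $\{\tilde P_tg:|g|\le1\}$ is equicontinuous on compact sets. By \eqref{lyap} it tends to zero uniformly at infinity.

Given $\eps>0$, take a large ball and a sufficiently fine finite partition of it. Let $\mathsf A$ be the finite rank operator which averages over each cell and gives $0$ outside the ball. Then
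\[
\|(1-\mathsf A)\tilde P_t\|_{L^\infty\to L^\infty}\le\eps,\qquad
\|(1-\mathsf A)\tilde P_t\|_{L^1\to L^1}\le2e^{\gamma_1+\gamma_N}.
\]
By interpolation the norm on $L^2$ is $O(\sqrt\eps)$. Hence $P_t$ is compact on $\cH$ for $0<t\le1$, and therefore for all $t>0$. It follows that $L$ has compact resolvent \cite[Theorem II.4.29]{EN}.

Let $\Pi$ be the spectral projection of $P_1$ for its finitely many eigenvalues of modulus at least $1$. Let $f$ be bounded. We have $W^{1/2}\in\cH$, so \eqref{conv1} with $\beta/2$ in place of $\beta$ shows that $P_l(f-\pi(f))\to0$ in $\cH$ as $l\to\infty$. No nonzero vector in the range of $\Pi$ has an orbit tending to zero, and thus $\Pi f=\pi(f)$. In particular $\pi$ is a bounded functional on $\cH$, and by density $\Pi f=\pi(f)$ for all $f\in\cH$. The rest of the spectrum of $P_1$ lies in a disc of radius less than $1$, which gives \eqref{conv2}. With Lemma \ref{L2bound}, part (i) is proved.

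\subsection{The critical and supercritical cases}

Let $k\ge k_*$ and $\mu=W^{-2}dz$. In the notation of Proposition \ref{slow} we put
\[
\mathcal B_A=\{|z-z^A|\le A^{-2k}\},\qquad \Omega_A=\{H\ge E_A-C_2(1+\eps_Am)\}.
\]
We have $\mu(\mathcal B_A)\ge cA^{-4kN}e^{-2\beta E_A}$, and $\mu(\{H\ge E\})\le CE^Ne^{-2\beta E}$ for $E\ge1$. Therefore
\begin{equation}\label{ratio}
\mu(\mathcal B_A)\ge e^{-C\log A-C\eps_Am}\,\mu(\Omega_A).
\end{equation}

Let $\cT$ be either $P_s$ with $s>0$, or $\lambda(\lambda-L)^{-1}$ with $\lambda=1/s$ large. In both cases $\cT$ is the transition operator after a time of mean $s$, which is independent of the noise and is either deterministic or exponentially distributed. Put $l=\lfloor m/(2s)\rfloor$. By Markov's inequality, the sum of $l$ independent copies of this time is at most $m$ with probability at least $1/2$.

Fix $R$ and let $\chi_R=\mathbf 1_{\{H>R\}}$. For large $A$ we have $\Omega_A\subset\{H>R\}$, so Proposition \ref{slow} gives
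\[
(\chi_R\cT)^l\,\mathbf 1_{\Omega_A}\ge\tfrac14\qquad\text{on }\mathcal B_A .
\]
By \eqref{ratio} it follows that
\[
\|\chi_R\cT\|_{\cH\to\cH}^{\,l}\ge\tfrac14\,e^{-C\log A-C\eps_Am}.
\]
We take the $l$-th root and let $A\to\infty$, recalling that $m=(\log A)^2$. Then we let $R\to\infty$. Since $\|\chi_R\mathsf K\|\to0$ for every compact operator $\mathsf K$, we obtain
\[
\|\cT\|_{\ess}\ge\limsup_{R\to\infty}\|\chi_R\cT\|\ge
\begin{cases}
e^{-Cs}&\text{if }k=k_*,\\
1&\text{if }k>k_*.
\end{cases}
\]
This proves (ii) and the first assertion of (iii). It also excludes \eqref{conv2} for $k>k_*$, since that estimate would give $\|P_t\|_{\ess}<1$ for large $t$.

Finally, suppose that $k>k_*$ and that \eqref{conv1} holds for some probability measure $\pi$. Then $\pi(W)<\infty$, as one sees by testing with truncations of $W$. Since $\eps_Am\to0$, Proposition \ref{slow} gives, for large $A$,
\[
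\tfrac12e^{-2\beta C_2}W(z^A)\le P_mW(z^A)\le\pi(W)+Ce^{-cm}W(z^A).
\]
This is impossible as $A\to\infty$. Part (iii), and with it Theorem \ref{main}, is proved.

\end{document}
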